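# The Singer conjecture for virtually special groups and the Charney–Davis conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Singer conjecture, in all dimensions, for closed aspherical manifolds whose fundamental group is virtually special, virtually RFRS or virtually bi-orderable. We deduce the Charney–Davis conjecture on flag spheres, and the Hopf sign conjecture for all nonpositively curved cubical manifolds. For the same groups, when they are of finite type, we prove the Davis–Okun conjecture that $L^2$-Betti numbers obstruct low-dimensional manifold models. Avramidi showed that a rationally acyclic universal cover does not suffice for such results. We show that acyclicity mod 2 does.

## 1. Introduction

### The conjectures

The *Singer conjecture* says that a closed aspherical $n$-manifold $M$ has $b_q^{(2)}(\widetilde M)=0$ for $q\ne n/2$. It implies the *Hopf–Thurston conjecture* that $(-1)^{n/2}\chi(M)\ge0$ for even $n$. Davis and Okun [DO] conjectured more generally that a group acting properly on a contractible $n$-manifold has $b_q^{(2)}=0$ for $q>n/2$.

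For a finite simplicial complex $L$ put
$$\kappa(L)=\sum_{\sigma\in L}(-1/2)^{\#\sigma},$$
where $\#\sigma$ is the number of vertices of $\sigma$ and the empty simplex is included. The *Charney–Davis conjecture* [CD] says that $(-1)^m\kappa(L)\ge0$ for every flag triangulation $L$ of $S^{2m-1}$.

### Previous results

The Singer conjecture is known in dimensions at most 3, for locally symmetric and Kähler hyperbolic manifolds, under strong curvature pinching, and when $\pi_1M$ has an infinite amenable normal subgroup. These results are due to Lott–Lück (with geometrization), Borel, Gromov, Donnelly–Xavier and Cheeger–Gromov; see [Lü, Chapter 11].

For Coxeter groups it was known for $n\le4$ [DO, OS]. In higher dimensions it was known for particular families, notably right-angled groups whose nerve is the barycentric subdivision of an odd-dimensional sphere [AOS2]. The Charney–Davis conjecture was known for 3-spheres [DO] and for families such as barycentric subdivisions [Ka]. It was open for flag 5-spheres.

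There are two negative results. Avramidi [Av] showed that the Singer and Davis–Okun conjectures fail if the universal cover is only assumed to be $\mathbb Q$-acyclic. Avramidi, Okun and Schreve [AOS1] showed that the mod $p$ analogue of the Singer conjecture fails for right-angled Coxeter groups, for every odd $p$. In [AOS3] they prove the mod 2 analogue for these groups when $n=3$ and leave the general case open.

### Results

Let $\mathcal H$ be the class of locally indicable groups $G$ such that $\mathbb F_2G$ has a Hughes-free division ring of fractions $\mathcal D$ (see §2). It is closed under subgroups, and it contains:

* all bi-orderable groups, by the Malcev–Neumann construction. This includes all subgroups of right-angled Artin groups, hence all special groups [HW1].
* all residually (amenable and locally indicable) groups, hence all finitely generated RFRS groups [Ja].

Conjecturally $\mathcal H$ contains every locally indicable group.

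**Theorem A.** *Let $M$ be a closed connected $n$-manifold which is aspherical or, more generally, has $\mathbb F_2$-acyclic universal cover. If $\pi_1M$ has a finite index subgroup in $\mathcal H$, then $b_q^{(2)}(\widetilde M)=0$ for all $q\neq n/2$. In particular $(-1)^{n/2}\chi(M)\ge0$ if $n$ is even.*

By Agol's theorem [Ag], this covers all closed aspherical manifolds whose fundamental group is hyperbolic and cocompactly cubulated. Examples are the Gromov–Thurston branched covers cubulated in [Gi] and the strict hyperbolizations treated in [LR].

Call a finite simplicial complex $L$ an *$\mathbb F_2$-homology $(n-1)$-sphere* if the link of every simplex $\sigma$, including the empty one, has the $\mathbb F_2$-homology of $S^{n-1-\#\sigma}$. Every triangulation of $S^{n-1}$ qualifies.

**Theorem B.**

1. *If the nerve of a Coxeter group $W$ is an $\mathbb F_2$-homology $(n-1)$-sphere, then $b_q^{(2)}(W)=0$ for $q\ne n/2$.*
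2. *Every flag $\mathbb F_2$-homology $(2m-1)$-sphere $L$ satisfies $(-1)^m\kappa(L)\ge0$.*
3. *Every closed $2m$-manifold $M$ which is a nonpositively curved cube complex satisfies $(-1)^m\chi(M)\ge0$.*

Part (3) makes no assumption on the fundamental group.

Both theorems follow from two more general ones. By a *free $G$-space* we mean the total space $Y$ of a principal $G$-covering. It has *finite type* if $Y/G$ is homotopy equivalent to a CW complex with finite skeleta. For $G\in\mathcal H$, the mod 2 $L^2$-Betti numbers are
$$\beta_q(Y;G)=\dim_{\mathcal D}H_q\big(\mathcal D\otimes_{\mathbb F_2G}C_*(Y;\mathbb F_2)\big).$$

**Theorem C.** *Let $G\in\mathcal H$ act freely and properly on an $n$-manifold $Y$, possibly with boundary and not necessarily cocompactly. Suppose that $H_j(Y;\mathbb F_2)=0$ for $j>d$. Then $\beta_q(Y;G)=0$ for $q>(n+d)/2$. If $Y$ has finite type, then also $b^{(2)}_q(Y;G)=0$ for these $q$.*

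The case $d=0$ proves the Davis–Okun conjecture for groups of type $F_\infty$ that are virtually in $\mathcal H$.

**Theorem D.** *Let $G\in\mathcal H$ and let $Y$ be a free $G$-space of finite type with $H^i(Y/G;\mathbb F_2G)=0$ for $i<n$. Then $\beta_q(Y;G)=b_q^{(2)}(Y;G)=0$ for $q<n/2$.*

*In particular, if $G\in\mathcal H$ has a finite classifying space and is an $n$-dimensional Poincaré duality group over $\mathbb F_2$, then $\beta_q(G)=b_q^{(2)}(G)=0$ for $q\ne n/2$.*

This includes the $\mathbb F_2$-Singer conjecture for right-angled Coxeter groups studied in [AOS3]. We do not prove the Singer conjecture for arbitrary fundamental groups.

### Method

There are two main steps. In §3 we show that, for any local system $V$ over $\mathbb F_2$, vanishing of cohomology with coefficients in $V\otimes V$ through degree $2p$ forces vanishing with coefficients in $V$ through degree $p$. In §4 we show that $\mathcal D\otimes\mathcal D$ is a flat $\mathbb F_2G$-module, although $\mathcal D$ itself need not be flat. So the cohomology of an aspherical $n$-manifold, with compact supports and coefficients in $\mathcal D\otimes\mathcal D$, vanishes below degree $n$, and the first step halves this range. In §5 we pass to characteristic zero.

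The first step uses Steenrod's cup-$i$ products. The role of the prime 2 is suggested by the van Kampen obstructions of [BKK, ADOS], and is analogous to the characteristic 2 anisotropy of Papadakis and Petrotou [PP]. The second step is an induction on the complexity of rational expressions, a method due to Hughes [Hu] and developed in [DHS, JL]. We give a self-contained version of it using ordinals.

## 2. Hughes-free division rings

From now on $k=\mathbb F_2$, and $\otimes$ without a subscript is taken over $k$. Left and right $G$-modules are identified through $g\mapsto g^{-1}$.

A group $G$ is *locally indicable* if each nontrivial finitely generated subgroup maps onto $\mathbb Z$. Let $G$ be such a group, let $\mathbb F$ be a field, and let $\mathcal D\supseteq \mathbb FG$ be a division ring generated, as a division ring, by $\mathbb FG$. For $H\le G$ let $\mathcal D_H$ be the division subring generated by $\mathbb FH$. The ring $\mathcal D$ is *Hughes-free* if the sum $\sum_{i\in\mathbb Z}\mathcal D_Nt^i$ is direct whenever $N\rtimes\langle t\rangle$ is a finitely generated subgroup of $G$ with $t\neq1$.

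We use three published results.

* **(F1)** [Hu] A Hughes-free division ring is unique up to an isomorphism fixing $\mathbb FG$.
* **(F2)** [Gr, Corollary 8.3] If $\mathcal D$ is Hughes-free and $H\le G$ is any subgroup, then the sum $\sum_{Hg\in H\backslash G}\mathcal D_Hg$ is direct. (For Malcev–Neumann series this is evident from supports.)
* **(F3)** [JL] For every locally indicable $G$, the division closure $\mathcal D^{\mathbb Q}$ of $\mathbb QG$ in the algebra of affiliated operators is a Hughes-free division ring. Hence, for $Y$ of finite type,
$$b_q^{(2)}(Y;G)=\dim_{\mathcal D^{\mathbb Q}}H_q\big(\mathcal D^{\mathbb Q}\otimes_{\mathbb ZG}C_*(Y)\big).$$

For $G\in\mathcal H$, the letter $\mathcal D$ will denote the Hughes-free division ring of $kG$. Since $\mathcal D_Nt^i=t^i\mathcal D_N$, the Hughes-free condition is left-right symmetric. So by (F1), the map $g\mapsto g^{-1}$ extends to an anti-automorphism of $\mathcal D$. Thus the $G$-module structures on $\mathcal D$ given by left and by right multiplication are isomorphic.

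## 3. A squaring lemma

In this section $G$ is any group and $Y$ is a free $G$-space. Fix a nonempty family $\mathcal A$ of subsets of $Y/G$ that is closed under finite intersections.

For a $kG$-module $U$, let $C^*(U)$ be the complex of equivariant singular cochains $c\colon C_*(Y;k)\to U$ for which there is an $A\in\mathcal A$ such that $c$ vanishes on all simplices lying over $A$. Let $H^*(U)$ be its cohomology. Taking $\mathcal A$ to be $\{\emptyset\}$, a single subspace, or the complements of compact sets gives ordinary, relative, or compactly supported cohomology with local coefficients. The functor $U\mapsto C^*(U)$ is exact, because the relative singular chain groups are free $kG$-modules.

**Proposition 3.1.** *Let $V$ be a $kG$-module, and give $V\otimes V$ the diagonal action. If $H^i(V\otimes V)=0$ for all $i\le2p$, then $H^i(V)=0$ for all $i\le p$.*

*Proof.* By induction on $p$ we may assume that $H^i(V)=0$ for $i<p$. Let $c\in C^p(V)$ be a cocycle. We show that it is a coboundary.

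Let $\tau$ be the flip of $V\otimes V$, and put $\nu=1+\tau$, so that $\nu^2=0$. Let $Z=\ker\nu$. If $(e_a)$ is a totally ordered basis of $V$, then $Z$ has a basis consisting of the $e_a\otimes e_a$ and the $\nu(e_a\otimes e_b)$ with $a<b$. It follows that $v\mapsto v\otimes v$ induces a $kG$-isomorphism $V\to Z/\operatorname{im}\nu$. So there is a surjective $kG$-map
$$\pi\colon Z\to V,\qquad \pi(v\otimes v)=v,\qquad\ker\pi=\operatorname{im}\nu .$$

Steenrod's cup-$i$ construction [St] gives natural maps $\Delta_i\colon C_*(Y;k)\to C_*(Y;k)\otimes C_*(Y;k)$ of degree $i\ge0$ satisfying
$$\partial\Delta_i+\Delta_i\partial=(1+T)\Delta_{i-1}.$$
Here $T$ is the flip and $\Delta_{-1}=0$. Each $\Delta_i\sigma$ is a sum of tensor products of faces of $\sigma$, and $\Delta_i\sigma=\sigma\otimes\sigma$ when $\dim\sigma=i$. By naturality the $\Delta_i$ are $G$-equivariant.

Extend $c$ by zero to chains of other degrees. For $0\le j\le2p$ put
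$$x_j=(c\otimes c)\circ\Delta_{2p-j}\in C^j(V\otimes V).$$
We have $(c\otimes c)\partial=0$ and $(c\otimes c)T=\tau(c\otimes c)$. Therefore
$$\delta x_{2p}=0,\qquad\delta x_j=\nu x_{j+1}\quad(j<2p).$$
Moreover $x_j=0$ for $j<p$, and $x_p(\sigma)=c(\sigma)\otimes c(\sigma)$. So $x_p$ takes values in $Z$, and $\pi x_p=c$.

We claim that there are $y_j\in C^j(V\otimes V)$, with $y_{2p}=0$ and $y_{-1}=0$, such that
$$x_j=\delta y_{j-1}+\nu y_j\qquad(0\le j\le2p).\tag{$E_j$}$$
Construct them by descending induction. Given $y_j$, the cochain $x_j+\nu y_j$ is a cocycle. This is clear for $j=2p$, and for $j<2p$ equation $(E_{j+1})$ gives
$$\delta(x_j+\nu y_j)=\nu(x_{j+1}+\delta y_j)=\nu^2y_{j+1}=0 .$$
Since $H^j(V\otimes V)=0$, a suitable $y_{j-1}$ exists.

If $p=0$, then $(E_0)$ gives $x_0=0$, so $c=0$. Assume that $p\ge1$.

Suppose that $0\le j\le p-1$ and $y_{j-1}=0$. This holds for $j=0$. Then $(E_j)$ says that $y_j$ takes values in $Z$. Applying $\pi$ to $(E_{j+1})$ gives
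$$\delta(\pi y_j)=\pi x_{j+1}.$$
If $j=p-1$, the right side is $c$, and we are done.

If $j<p-1$, then $\pi y_j$ is a cocycle, and hence a coboundary because $H^j(V)=0$. By exactness of $C^*(-)$ we can write
$$y_j=\delta w+\nu z,\qquad w\in C^{j-1}(Z),\quad z\in C^j(V\otimes V).$$
Replace $y_j$ by $0$ and $y_{j+1}$ by $y_{j+1}+\delta z$. Since the old $y_j$ satisfies $\nu y_j=0$ and $\delta y_j=\nu\delta z$, all the equations $(E_i)$ remain true. We can therefore pass from $j$ to $j+1$, and we eventually reach $j=p-1$. ∎

## 4. The tensor square of $\mathcal D$ is flat

**Theorem 4.1.** *If $G\in\mathcal H$, then $\mathcal D\otimes\mathcal D$, with the diagonal action $(a\otimes b)g=ag\otimes bg$, is a flat $kG$-module.*

For $H\le G$ and a left $kG$-module $M$, put
$$F_H(M)=(\mathcal D_H\otimes\mathcal D_H)\otimes_{kH}M .$$
This is a left module over the ring $\mathcal D_H\otimes\mathcal D_H$. We write its generators as $[a,b,m]$, so that $[ah,bh,m]=[a,b,hm]$ for $h\in H$.

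The natural map $F_H(kG)\to F_G(kG)=\mathcal D\otimes\mathcal D$ identifies the summand of the coset $Hg$ with $\mathcal D_Hg\otimes\mathcal D_Hg$. By (F2) this map is injective. Hence
$$F_H(kG)\to F_K(kG)\ \text{ is injective whenever } H\le K\le G.\tag{1}$$

### 4.1. Laurent expansions

Let $H\le G$ be finitely generated, let $\phi\colon H\to\mathbb Z$ be onto with kernel $N$, and choose $t$ with $\phi(t)=1$. Put $S_i=\mathcal D_Nt^i$.

The ring $S=\bigoplus_iS_i$ is a skew Laurent polynomial ring over a division ring. So it is an Ore domain, and its division ring of fractions is $\mathcal D_H$. Consequently $\mathcal D_H$ embeds in both skew Laurent series division rings
$$S^+=\mathcal D_N((t)),\qquad S^-=\mathcal D_N((t^{-1})).$$
Write $\sum_ia_i^\pm$, with $a_i^\pm\in S_i$, for the two expansions of $a\in\mathcal D_H$. Thus $a_i^+=0$ for $i\ll0$ and $a_i^-=0$ for $i\gg0$. We expand the two tensor factors in opposite directions.

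**Lemma 4.2.** *For $d\in\mathbb Z$, the finite sums*
$$\theta_d[a,b,m]=\sum_{j\in\mathbb Z}\big[\,t^{-d}a^+_{d+j}t^{-j},\ b^-_jt^{-j},\ t^jm\,\big]$$
*define linear maps $\theta_d\colon F_H(M)\to F_N(M)$, natural in $M$. If $\theta_d(z)=0$ for all $d$, then $z=0$.*

*Proof.* Grade the ring $S\otimes S$ by giving $S_i\otimes S_j$ degree $i-j$. Every $h\otimes h$ has degree zero. So $Q=(S\otimes S)\otimes_{kH}M$ is a graded module, $Q=\bigoplus_dQ_d$.

The degree zero part of $S\otimes S$ is $(\mathcal D_N\otimes\mathcal D_N)\otimes_{kN}kH$. Hence $Q_0=F_N(M)$. Left multiplication by $t^{-d}\otimes1$ identifies $Q_d$ with $Q_0$.

Let $\widehat Q$ be the space of formal sums $\sum_dq_d$ with $q_d\in Q_d$ and $q_d=0$ for $d\ll0$. The action of $S\otimes S$ on $Q$ extends to an action of $S^+\otimes S^-$ on $\widehat Q$, because only finitely many terms contribute to each degree. So $\widehat Q$ is a $\mathcal D_H\otimes\mathcal D_H$-module, and the inclusion $Q\subseteq\widehat Q$ induces a module map
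$$\theta\colon F_H(M)=(\mathcal D_H\otimes\mathcal D_H)\otimes_{S\otimes S}Q\longrightarrow\widehat Q .$$
Under the identifications above, its components are the $\theta_d$.

By taking common left denominators, any $z\in F_H(M)$ can be written as $(s^{-1}\otimes s'^{-1})\otimes q$ with $s,s'\in S\setminus\{0\}$ and $q\in Q$. If $\theta(z)=0$, then $q=(s\otimes s')\theta(z)=0$, so $z=0$. ∎

### 4.2. Weights of rational expressions

Let $\oplus$ and $\odot$ be the natural (Hessenberg) sum and product of ordinals. We use their standard properties:

* They are commutative and associative, and $\odot$ distributes over $\oplus$.
* The sum is strictly increasing in each variable. So is the product, when the other variable is nonzero.
* For each $\lambda$, the ordinals below $\omega^{\omega^\lambda}$ are closed under both operations.

An *expression over* $K\le G$ is a formal term built from *letters* $g\in K$ by sums, products and inverses. Each expression has a *value* in $\mathcal D_K$, and only expressions with nonzero value may be inverted. Since $k=\mathbb F_2$, every element of $\mathcal D_K$ is the value of an expression. In equations in $\mathcal D$ or in $F_K(M)$, an expression stands for its value.

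Define the *weight* of an expression by
$$|g|=1,\qquad|\alpha+\beta|=|\alpha|\oplus|\beta|,\qquad|\alpha\beta|=|\alpha|\odot|\beta|,\qquad|\alpha^{-1}|=\omega^{\omega^{|\alpha|}}.$$
Here $\alpha^{-1}$ is the formal inverse; the inverse of a group element is itself a letter. Multiplying by a letter does not change the weight.

We also use an *empty* symbol, of value $0$ and weight $0$. Empty summands are omitted, and a product with an empty factor is empty. Expressions are nonempty unless we say otherwise.

An expression is *pointed* if it is built from the letter $1$ by the operations $\beta+\gamma g$ (with $g$ a letter), $\beta\gamma$ and $\beta^{-1}$, applied to pointed $\beta$ and $\gamma$.

Given $\phi\colon H\to\mathbb Z$ as in §4.1, we define *homogeneous* expressions over $H$ recursively:

* A letter $g$ is homogeneous of degree $\phi(g)$.
* A sum of two homogeneous expressions of the same degree is homogeneous of that degree.
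* Products and inverses of homogeneous expressions are homogeneous, with degrees added or negated.

Homogeneity is a property of the formal term. It implies that the value lies in $S_i$, where $i$ is the degree.

**Lemma 4.3.**

*(a) For every expression $\alpha$ over $K$ there are $g\in K$ and pointed expressions $\alpha',\alpha''$ over $K$, both of weight $|\alpha|$, such that $\alpha=\alpha'g=g\alpha''$ in $\mathcal D$.*

*(b) A pointed homogeneous expression has degree $0$, and all its letters lie in $N$.*

*(c) Let $\alpha$ be homogeneous of degree $i$, and let $g,h\in H$ satisfy $\phi(g)+i+\phi(h)=0$. Then $g\alpha h$ is the value of an expression over $N$ of weight $|\alpha|$.*

*Proof.* Each part is an induction on the construction of the expression.

(a) Let ${}^g\gamma$ be obtained from $\gamma$ by replacing each letter $h$ with the letter $ghg^{-1}$. This preserves weight and pointedness, and it conjugates the value. So it suffices to find $\alpha'$. For a letter use $g=1\cdot g$. For the induction step use
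$$\beta g+\gamma h=\big(\beta+\gamma(hg^{-1})\big)g,\qquad(\beta g)(\gamma h)=(\beta\cdot{}^g\gamma)\,gh,\qquad(\beta g)^{-1}=({}^{g^{-1}}\beta)^{-1}g^{-1}.$$

(b) Subexpressions of a homogeneous expression are homogeneous. In $\beta+\gamma g$, both $\beta$ and $\gamma$ have degree $0$ by induction, so $\phi(g)=0$. The other cases are immediate.

(c) Letters and sums are immediate. For products use $g\beta\gamma h=(g\beta u)(u^{-1}\gamma h)$, with $u$ a suitable power of $t$. For inverses use $g\beta^{-1}h=(h^{-1}\beta g^{-1})^{-1}$. ∎

A *decomposition* of an expression $\alpha$ over $H$ is a family $(\alpha_i)_{i\in\mathbb Z}$, with each $\alpha_i$ empty or homogeneous of degree $i$, such that:

* **(D1)** $\bigoplus_{i\in I}|\alpha_i|\le|\alpha|$ for every finite $I\subset\mathbb Z$;
* **(D2)** if $|\alpha_i|=|\alpha|$, then $\alpha$ is homogeneous of degree $i$.

**Lemma 4.4.** *Let $(\beta_i)$ and $(\gamma_j)$ be decompositions of $\beta$ and $\gamma$, and let $\Pi\subset\mathbb Z^2$ be finite. Then*
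$$\bigoplus_{(i,j)\in\Pi}|\beta_i|\odot|\gamma_j|\ \le\ |\beta|\odot|\gamma|.$$
*Suppose that equality holds and that both coordinate projections are injective on $\Pi$. Then $\beta$ and $\gamma$ are homogeneous, and $(\deg\beta,\deg\gamma)\in\Pi$.*

*Proof.* Discard the pairs that contribute $0$, and let $I$ and $J$ be the projections of the remaining set $\Pi$. By distributivity and (D1),
$$\bigoplus_{\Pi}|\beta_i|\odot|\gamma_j|\le\bigoplus_{I\times J}|\beta_i|\odot|\gamma_j|=\Big(\bigoplus_I|\beta_i|\Big)\odot\Big(\bigoplus_J|\gamma_j|\Big)\le|\beta|\odot|\gamma| .$$
All terms indexed by $I\times J$ are nonzero, so equality forces $\Pi=I\times J\ne\emptyset$. If the projections are injective, $\Pi$ is a single pair $(i,j)$. Strict monotonicity then gives $|\beta_i|=|\beta|$ and $|\gamma_j|=|\gamma|$. Now apply (D2). ∎

**Lemma 4.5.** *Let $\alpha$ be an expression over $H$ with value $a$. For each sign, $\alpha$ has a decomposition $(\alpha_i^\pm)$ such that $\alpha_i^\pm$ has value $a_i^\pm$ and is empty for $\pm i\ll0$.*

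*Proof.* By symmetry we treat the sign $+$, and we omit it. We induct on the construction of $\alpha$.

If $\alpha$ is homogeneous, for example a letter, take $\alpha$ itself in its degree and the empty symbol in all other degrees. From now on assume that $\alpha$ is not homogeneous.

If $\alpha=\beta+\gamma$, put $\alpha_i=\beta_i+\gamma_i$. Then (D1) is clear. If $|\alpha_i|=|\alpha|$, then $|\beta_i|=|\beta|$ and $|\gamma_i|=|\gamma|$, which gives (D2).

If $\alpha=\beta\gamma$, put $\alpha_i=\sum_j\beta_j\gamma_{i-j}$. This is a finite sum, and Lemma 4.4 gives (D1) and (D2).

If $\alpha=\beta^{-1}$, then $\beta$ is not homogeneous, so $|\beta_i|<|\beta|$ for all $i$. Let $b\ne0$ be the value of $\beta$, and let $j$ be least with $b_j\ne0$. In $S^+$, which has characteristic 2,
$$b^{-1}=\sum_{r\ge0}\Big(b_j^{-1}\sum_{i>j}b_i\Big)^rb_j^{-1}.$$
Each component of this series is a finite sum of products of $b_j^{-1}$ and the $b_i$. Define the components of $\alpha$ to be the corresponding expressions in $\beta_j^{-1}$ and the $\beta_i$. All these factors have weight less than $\omega^{\omega^{|\beta|}}=|\alpha|$. The ordinals below $|\alpha|$ are closed under $\oplus$ and $\odot$. So (D1) holds with strict inequality, and (D2) is vacuous. ∎

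### 4.3. Proof of Theorem 4.1

Let $M$ be a left ideal of $kG$. By the ideal criterion for flatness, we must show that $F_G(M)\to F_G(kG)$ is injective. We prove the following statement by induction on the ordinal $\lambda$, for all subgroups $K\le G$ simultaneously.

> Let $z=\sum_{l=1}^r[\alpha_l,\beta_l,m_l]\in F_K(M)$, where the $\alpha_l,\beta_l$ are expressions over $K$ and the *total weight* $\bigoplus_l|\alpha_l|\odot|\beta_l|$ equals $\lambda$. If $z$ maps to $0$ in $F_K(kG)$, then $z=0$.

If $\lambda=0$, the sum is empty. Assume that $\lambda>0$.

*Normalization.* By Lemma 4.3(a) and the relation $[a,bh,m]=[ah^{-1},b,hm]$, we can rewrite $z$, with the same total weight, as
$$z=\sum_l[g_l\alpha_l,\beta_l,m_l],$$
where $g_l\in K$ and all $\alpha_l,\beta_l$ are pointed. After multiplying $z$ on the left by the unit $g_1^{-1}\otimes1$, we may assume that $g_1=1$.

Let $H\le K$ be generated by the $g_l$ and all letters of the $\alpha_l$ and $\beta_l$. The same formula defines an element $z'\in F_H(M)$ that maps to $z$. By (1), $z'$ maps to $0$ in $F_H(kG)$. It suffices to show that $z'=0$.

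If $H$ is trivial, then $F_H(M)\to F_H(kG)$ is the inclusion $M\subseteq kG$, so $z'=0$. Otherwise local indicability gives a surjection $\phi\colon H\to\mathbb Z$. Let $N$ be its kernel.

*The weight drops.* Fix $d\in\mathbb Z$. By naturality, $\theta_d(z')\in F_N(M)$ maps to $0$ in $F_N(kG)$. By Lemmas 4.5 and 4.3(c), it can be written using expressions over $N$, with total weight
$$\lambda_d=\bigoplus_l\bigoplus_j\big|(g_l\alpha_l)^+_{d+j}\big|\odot\big|(\beta_l)^-_j\big| .$$
Only finitely many terms here are nonzero, and Lemma 4.4 gives $\lambda_d\le\lambda$.

Suppose that $\lambda_d=\lambda$. Then equality holds in Lemma 4.4 for each $l$. So $g_l\alpha_l$ and $\beta_l$ are homogeneous, and $\deg(g_l\alpha_l)-\deg\beta_l=d$. By Lemma 4.3(b), all letters of $\alpha_l$ and $\beta_l$ lie in $N$, and $\phi(g_l)=d$ for every $l$. Since $g_1=1$, we get $d=0$. Thus $\phi$ vanishes on all the generators of $H$, a contradiction.

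Hence $\lambda_d<\lambda$, and $\theta_d(z')=0$ by induction. This holds for every $d$, so $z'=0$ by Lemma 4.2. ∎

**Corollary 4.6.** *If $G\in\mathcal H$, then $\operatorname{Tor}^{kG}_j(\mathcal D,\mathcal D)=0$ and $H^j(G;\operatorname{End}_k\mathcal D)=0$ for all $j>0$.*

*Proof.* The first group is $H_j(G;\mathcal D\otimes\mathcal D)$, which vanishes by flatness. The second is
$$\operatorname{Ext}^j_{kG}(\mathcal D,\mathcal D)\cong\operatorname{Hom}_{\mathcal D}\big(\operatorname{Tor}_j^{kG}(\mathcal D,\mathcal D),\mathcal D\big).\qquad∎$$

## 5. From characteristic two to characteristic zero

**Proposition 5.1.** *If $G\in\mathcal H$ and $Y$ is a free $G$-space of finite type, then $b_q^{(2)}(Y;G)\le\beta_q(Y;G)$ for all $q$.*

This is known for residually torsion-free nilpotent groups (see [AOS3, §3]), which suffices for virtually special groups and for Theorem B. Corollary 4.6 lets us prove it for all of $\mathcal H$.

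*Proof.* Both numbers are computed from a single complex of finitely generated free $\mathbb ZG$-modules. The rank of a matrix over a division ring is the largest size of an invertible square submatrix. So by (F3) it suffices to prove the following: a square matrix over $\mathbb ZG$ that is invertible over $\mathcal D$ is invertible over $\mathcal D^{\mathbb Q}$.

*Step 1: lifting the module $\mathcal D$.* Choose a $k$-basis of $\mathcal D$, and let $V_m$ be the free $\mathbb Z/2^m$-module on it. For $m\ge1$ there is a group extension
$$1\to\operatorname{End}_k\mathcal D\to\operatorname{Aut}V_{m+1}\to\operatorname{Aut}V_m\to1,$$
where the first map is $X\mapsto1+2^mX$. Start with the action of $G$ on $V_1=\mathcal D$ by left multiplication. The successive obstructions to lifting it lie in $H^2(G;\operatorname{End}_k\mathcal D)=0$. We obtain a ring homomorphism
$$\mathbb ZG\to\mathcal E:=\varprojlim_m\operatorname{End}V_m .$$
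The ring $\mathcal E$ is 2-adically complete and separated, has no 2-torsion, and satisfies $\mathcal E/2\mathcal E=\operatorname{End}_k\mathcal D$. We regard $\mathcal D$ as the subring of left multiplications in $\operatorname{End}_k\mathcal D$.

*Step 2: lifting the rings $\mathcal D_H$.* For $H\le G$, let $R$ be the division closure in $\mathcal E$ of the image of $\mathbb ZH$. This is the smallest subring containing that image and the inverse of each of its elements that is a unit of $\mathcal E$. An element of $\mathcal E$ is a unit exactly when it is a unit mod 2. It follows that reduction mod 2 maps $R$ onto $\mathcal D_H$. Let $\mathfrak m=R\cap2\mathcal E$ be the kernel.

Put $\bar R=R/2R$ and $\bar{\mathfrak m}=\mathfrak m/2R$. A ring homomorphism out of $R$ is determined by its values on $\mathbb ZH$, so $kH\to\bar R$ is a ring epimorphism. Hence tensor products of $\bar R$-modules over $kH$ and over $\bar R$ agree. Applying $\mathcal D_H\otimes_{kH}-$ to $0\to\bar{\mathfrak m}\to\bar R\to\mathcal D_H\to0$ gives an exact sequence
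$$\operatorname{Tor}_1^{kH}(\mathcal D_H,\mathcal D_H)\to\bar{\mathfrak m}/\bar{\mathfrak m}^2\xrightarrow{\,0\,}\mathcal D_H .$$
Corollary 4.6, applied to $H$, yields $\bar{\mathfrak m}=\bar{\mathfrak m}^2$. Therefore
$$\mathfrak m=2R+\mathfrak m^r\subseteq2R+2^r\mathcal E\qquad\text{for all }r\ge1 .$$

Let $\mathcal O_H$ be the 2-adic closure of $R$ in $\mathcal E$. Suppose that $y\in\mathcal E$ and $2y\in\mathcal O_H$. Then $2y\in\mathfrak m+2^r\mathcal E\subseteq2R+2^r\mathcal E$ for every $r\geq1$. Dividing by 2 shows that $y\in\mathcal O_H$. Thus
$$\mathcal O_H\cap2\mathcal E=2\mathcal O_H,\qquad\mathcal O_H/2\mathcal O_H=\mathcal D_H .$$
By completeness, each nonzero element of $\mathcal O_H$ is a power of 2 times a unit. So $\mathcal O_H[\frac12]$ is a division ring.

*Step 3: identifying $\mathcal D^{\mathbb Q}$.* Representatives of distinct cosets $Hg$ are left linearly independent over $\mathcal O_H[\frac12]$ in $\mathcal O_G[\frac12]$. Indeed, a nontrivial relation can be scaled so that its coefficients lie in $\mathcal O_H$ but not all in $2\mathcal O_H$, and its reduction mod 2 then contradicts (F2).

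So $\mathbb QG$ embeds in $\mathcal O_G[\frac12]$, and the division subring it generates is Hughes-free. By (F1) this subring is $\mathcal D^{\mathbb Q}$.

A square matrix over $\mathbb ZG$ that is invertible over $\mathcal D=\mathcal O_G/2\mathcal O_G$ is invertible over $\mathcal O_G$, by completeness. Rank is unchanged by extension of division rings, so the matrix is invertible over $\mathcal D^{\mathbb Q}$. ∎

## 6. Proofs of the main theorems

Write $E=\mathcal D\otimes\mathcal D$.

**Proof of Theorem D.** Let $C_*$ be a complex of finitely generated free $kG$-modules that is chain homotopy equivalent to $C_*(Y;k)$. Then $\operatorname{Hom}_{kG}(C_*,E)=\operatorname{Hom}_{kG}(C_*,kG)\otimes_{kG}E$. By Theorem 4.1,
$$H^i(Y/G;E)\cong H^i(Y/G;kG)\otimes_{kG}E=0\qquad(i<n).$$
Proposition 3.1 gives $H^q(Y/G;\mathcal D)=0$ for $2q<n$. This group is the $\mathcal D$-dual of $H_q(\mathcal D\otimes_{kG}C_*)$, so $\beta_q(Y;G)=0$. Proposition 5.1 gives $b_q^{(2)}(Y;G)=0$.

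For a Poincaré duality group over $k$ we have $H^i(G;kG)=0$ for $i<n$, and $H_q(G;\mathcal D)\cong H^{n-q}(G;\mathcal D)$. This gives the vanishing for $q>n/2$ as well. ∎

**Proof of Theorem C.** Removing the boundary does not change the equivariant homotopy type, so assume that $X=Y/G$ has no boundary. Poincaré duality holds for every local system of $k$-vector spaces on $X$. Together with Theorem 4.1 it gives
$$H^i_c(X;E)\cong H_{n-i}(X;E)\cong E\otimes_{kG}H_{n-i}(Y;k)=0\qquad(i<n-d).$$
Proposition 3.1, with compact supports, gives $H^p_c(X;\mathcal D)=0$ for $2p<n-d$. By Poincaré duality again, $H_q(X;\mathcal D)=0$ when $2(n-q)<n-d$, that is, when $q>(n+d)/2$. The last assertion follows from Proposition 5.1. ∎

**Proof of Theorem A.** Since $L^2$-Betti numbers are multiplicative in finite covers, we may assume that $G=\pi_1M$ lies in $\mathcal H$. A closed manifold has the homotopy type of a finite complex, so $\widetilde M$ has finite type.

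Theorem C with $d=0$ gives the vanishing for $q>n/2$. Since $H^i(M;kG)\cong H_{n-i}(\widetilde M;k)=0$ for $i<n$, Theorem D gives the vanishing for $q<n/2$. The sign of the Euler characteristic follows from $\chi(M)=\sum_q(-1)^qb_q^{(2)}(\widetilde M)$. ∎

**Proof of Theorem B.** (1) The group $W$ acts properly and cocompactly on its Davis complex $\Sigma$. This is a contractible cell complex in which every vertex link is the nerve [Da, Chapters 7–8]. So $\Sigma$ is a polyhedral $k$-homology $n$-manifold, and $H^i_c(\Sigma;k)\cong H_{n-i}(\Sigma;k)$.

By [HW2], some finite index subgroup $G\le W$ embeds in a right-angled Artin group. (If $W$ is right-angled, its commutator subgroup does.) Then $G\in\mathcal H$, and $\Sigma/G$ is a finite classifying space for $G$. The cohomology $H^*(G;kG)=H^*_c(\Sigma;k)$ is $k$, concentrated in degree $n$. So $G$ is an $n$-dimensional Poincaré duality group over $k$. Theorem D and multiplicativity give (1).

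(2) A flag complex $L$ is the nerve of a right-angled Coxeter group $W_L$, whose rational Euler characteristic is $\kappa(L)$ [CD, DO]. By (1),
$$(-1)^m\kappa(L)=(-1)^m\sum_q(-1)^qb_q^{(2)}(W_L)=b_m^{(2)}(W_L)\ge0 .$$

(3) A $j$-cube has $2^j$ corners, so $\chi(M)=\sum_v\kappa(\operatorname{Lk}v)$, where $v$ runs over the vertices. Each link is flag because $M$ is nonpositively curved. It is an $\mathbb F_2$-homology $(2m-1)$-sphere because $M$ is a manifold. Apply (2). ∎

## 7. Sharpness and the rational models

**The bound in Theorem C is attained.** Let $X$ be the product of $m$ closed hyperbolic surfaces and a sphere $S^d$ with $d\ge2$. Then $n=2m+d$, and $b_q^{(2)}(\widetilde X)\ne0$ for $q=m+d=(n+d)/2$.

**The field $\mathbb F_2$ cannot be replaced by $\mathbb Q$.** Let $G$ be the product of $r\ge4$ free groups of rank two. Then $G\in\mathcal H$ and $b_r^{(2)}(G)=1$. Avramidi [Av] constructs a compact $(r+3)$-manifold with fundamental group $G$ and $\mathbb Q$-acyclic universal cover $Y$. Theorem C shows that every such $Y$ has $H_j(Y;\mathbb F_2)\neq0$ for some $j\ge r-3$.

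**The integral obstruction.** It is asked in [Av] what obstructs carrying out this construction integrally. Its first step is already obstructed. That step builds rationally, for each $p\ge2$, a $G$-complex $B$ with a fixed base point whose reduced homology is the dualizing module $D$ of $G$, concentrated in degree $p$.

Suppose that such a $B$ exists integrally. The equivariant cohomology of the pair $(B\times EG,\,*\times EG)$ in degree $i$, with coefficients in a $kG$-module $U$, is
$$\operatorname{Ext}_{kG}^{i-p}(D/2D,U)\cong H_{r+p-i}(G;U).$$
For $U=\mathcal D\otimes\mathcal D$ this vanishes when $i<r+p$, by Theorem 4.1. For $U=\mathcal D$ it is nonzero when $i=p$, by Proposition 5.1. So Proposition 3.1 forces $2p\ge r+p$, that is, $p\ge r$.

## References

[ADOS] G. Avramidi, M. Davis, B. Okun, K. Schreve, *The action dimension of right-angled Artin groups*, Bull. London Math. Soc. 48 (2016).

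[Ag] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AOS1] G. Avramidi, B. Okun, K. Schreve, *Mod $p$ and torsion homology growth in nonpositive curvature*, Invent. Math. 226 (2021).

[AOS2] G. Avramidi, B. Okun, K. Schreve, *Edge subdivisions and the $L^2$-homology of right-angled Coxeter groups*, arXiv:2411.08009.

[AOS3] G. Avramidi, B. Okun, K. Schreve, *Reflections on branched covers*, arXiv:2610.02723.

[Av] G. Avramidi, *Rational manifold models for duality groups*, arXiv:1506.06293.

[BKK] M. Bestvina, M. Kapovich, B. Kleiner, *Van Kampen's embedding obstruction for discrete groups*, Invent. Math. 150 (2002).

[CD] R. Charney, M. Davis, *The Euler characteristic of a nonpositively curved, piecewise Euclidean manifold*, Pacific J. Math. 171 (1995).

[Da] M. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton University Press, 2008.

[DHS] W. Dicks, D. Herbera, J. Sánchez, *On a theorem of Ian Hughes about division rings of fractions*, Comm. Algebra 32 (2004).

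[DO] M. Davis, B. Okun, *Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled Coxeter groups*, Geom. Topol. 5 (2001).

[Gi] A. Giralt, *Cubulation of Gromov–Thurston manifolds*, Groups Geom. Dyn. 11 (2017).

[Gr] J. Gräter, *Free division rings of fractions of crossed products of groups with Conradian left-orders*, Forum Math. 32 (2020).

[Hu] I. Hughes, *Division rings of fractions for group rings*, Comm. Pure Appl. Math. 23 (1970).

[HW1] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[HW2] F. Haglund, D. Wise, *Coxeter groups are virtually special*, Adv. Math. 224 (2010).

[Ja] A. Jaikin-Zapirain, *The universality of Hughes-free division rings*, Selecta Math. 27 (2021).

[JL] A. Jaikin-Zapirain, D. López-Álvarez, *The strong Atiyah and Lück approximation conjectures for one-relator groups*, Math. Ann. 376 (2020).

[Ka] K. Karu, *The cd-index of fans and posets*, Compos. Math. 142 (2006).

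[LR] J.-F. Lafont, L. Ruffoni, *Special cubulation of strict hyperbolization*, Invent. Math. 236 (2024).

[Lü] W. Lück, *$L^2$-Invariants: Theory and Applications to Geometry and K-Theory*, Springer, 2002.

[OS] B. Okun, K. Schreve, *The $L^2$-(co)homology of groups with hierarchies*, Algebr. Geom. Topol. 16 (2016).

[PP] S. Papadakis, V. Petrotou, *The characteristic 2 anisotropicity of simplicial spheres*, arXiv:2012.09815.

[St] N. Steenrod, *Products of cocycles and extensions of mappings*, Ann. of Math. 48 (1947).
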